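\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\lcm}{lcm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\begin{document}

\title[Belyi Divisors and Periodic Square Roots]
      {Belyi Divisors and Periodic Square Roots: a Uniform Bound for the Torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that over the number fields of bounded degree there are, up to rescaling, only finitely many squarefree polynomials $f$ of given degree for which the power series $\sqrt f$ has a periodic continued fraction. This answers the finiteness question in Platonov's periodicity problem in every genus. It follows from an unconditional bound, polynomial in the degree of the field, for the order of a divisor of bounded size some multiple of which is the divisor of a Belyi function. The same bound gives large Galois orbits for plane trees with boundedly many odd vertices, and it bounds the finite projective monodromy groups of second order Fuchsian equations with given non-integral exponent differences.
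\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

It goes back to Abel that the periodicity of continued fractions in a hyperelliptic function field is governed by torsion in the Jacobian. Let $K$ be a number field and let $f\in K[x]$ be squarefree of degree $k\geq3$, with $f(0)$ a non-zero square. Then $\sqrt f\in K((x))$ has a continued fraction with partial quotients in $K[1/x]$. Platonov's problem is to describe the $f$ for which this continued fraction is periodic. The basic question is whether they are finite in number, up to the substitutions $f(x)\mapsto af(bx)$.

For cubic polynomials finiteness was proved over $\Q$ by Platonov and Fedorov \cite{PF}, and over the fields of degree at most $6$ by Platonov, Petrunin and Zhgoon \cite{PP1,PZP}. In arbitrary odd degree there is a classification under the assumption that the fundamental $S$-unit has small degree \cite{PP2}. The obstacle to a general result is to bound this degree, that is, the order of a torsion point on the Jacobian of $y^2=f(x)$. For $k\leq4$ Merel's theorem \cite{merel} provides such a bound. In higher genus the uniform boundedness conjecture is open over number fields (see \cite{GG} for a conditional result), and for $k\geq5$ we know of no earlier finiteness theorem, even over $\Q$.

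We prove finiteness for every $k$, and simultaneously for all fields of degree at most $d$ (Theorem \ref{thm:cf}). To do so we establish uniform boundedness for a class of torsion points which contains the ones that occur here. Let $X$ be a curve of genus $g\geq1$. We call a divisor $D$ on $X$ a \emph{Belyi divisor} if a positive multiple of $D$ is the divisor of a Belyi function, and we call the degree of the positive part of $D$ its \emph{size}. If $D$ is a Belyi divisor of size $b$, and if $X$ and $D$ are defined over a number field of degree $d$, then the order of $D$ in the Jacobian satisfies
\begin{equation}\label{intro:torsion}
  \ord(D)\leq c(g,b)\,d^{\kappa(g)}
\end{equation}
(Theorem \ref{thm:torsion}). Over $\Qb$ there are Belyi divisors of size one and of arbitrarily large order in every genus.

The bound \eqref{intro:torsion} has two further consequences. Pakovich \cite{pakovich} attached a torsion point on a hyperelliptic Jacobian to every plane tree, and he deduced from Merel's theorem a lower bound for the Galois orbits of trees with four vertices of odd valence. We obtain a polynomial lower bound for any fixed number of such vertices (Proposition \ref{prop:trees}). Similarly, Lam\'e equations with dihedral monodromy are known to correspond to torsion points on elliptic curves and to Belyi functions \cite{BW,litcanu}. We bound the finite projective monodromy groups of second order Fuchsian equations with any number of singular points, the exponent differences being fixed and non-integral (Theorem \ref{thm:ode}).

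The main step is an estimate for the Faltings height $h(X)$. If $X$ has a Belyi function $\phi$ of degree $N$ then $h(X)\leq 13\cdot10^6gN^5$, by a theorem of Javanpeykar \cite{jav}. We show that
\begin{equation}\label{intro:height}
  h(X)\leq c(g,n)\,d^{gn}(\log N)^{gn+1}
\end{equation}
when $\phi$ has $n$ distinct zeros and poles and is defined over a field of degree $d$. As the torsion is polynomially bounded in terms of $d$ and $h(X)$, an estimate which is polynomial in $\log N$ is what is needed for \eqref{intro:torsion}.

To prove \eqref{intro:height} we apply the product formula to the leading coefficient of the Wronskian of the holomorphic differentials at a critical point of $\phi$. (The use of the Wronskian to bound $h(X)$ is standard, see \cite[Sect.\ 2.4]{jav}.) We show that a place above $p$ contributes only if $p$ divides a non-zero slope of $\log|\phi|$ on the reduction graph. When this graph is small, Kirchhoff's formula leaves few possibilities for the slopes. When it is large, Noether's formula shows that the contribution is a small fraction of the height itself.

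The Belyi condition is essential in the local argument, and we obtain nothing on arbitrary torsion points. It would be interesting to know whether the factor $d^{gn}$ can be removed from \eqref{intro:height}.

Section \ref{sec:prel} collects the notation and the results that we quote. The local estimates are proved in Section \ref{sec:local}, and they are combined in Section \ref{sec:height} into the bound for the height. Section \ref{sec:torsion} contains the proof of \eqref{intro:torsion}, which is applied to trees and continued fractions in Section \ref{sec:cf} and to differential equations in Section \ref{sec:ode}.

\section{Preliminaries}\label{sec:prel}

Curves are smooth, projective and geometrically connected. The letter $c$ denotes positive constants, not always the same, which depend only on the indicated parameters. All of them are effective.

A \emph{Belyi function} on a curve $X$ over $\Qb$ is a non-constant rational function $\phi$ which is branched only over $0,1,\infty$. Assume that $X$ has genus $g\geq1$, so that $N=\deg\phi\geq3$. We write
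\begin{equation*}
  \dv\phi=\sum_{j=1}^n n_jP_j,\qquad \omega=\frac{d\phi}{\phi},\qquad \chi=2g-2+n\geq2,
\end{equation*}
with distinct points $P_j$ and $n_j\neq0$. The poles of $\omega$ are the $P_j$; they are simple, with residues $n_j$. Let $Z$ be the set of zeros of $\omega$. The Belyi condition says precisely that $\phi=1$ on $Z$. If $e_z\geq2$ is the order of $\phi-1$ at $z\in Z$, then $\sum_z(e_z-1)=\chi$, hence
\begin{equation}\label{eq:count}
  1\leq\#Z\leq\chi,\qquad \sum_{z\in Z}e_z\leq2\chi.
\end{equation}
The $P_j$ and the points of $Z$ will be called the \emph{marked points}.

\smallskip

We need the description of functions and differentials on a semistable curve over $\C_p$; see \cite{BL,BPR}, and \cite{CTT} for differentials and their use in the study of wild covers. We normalize $|p|=1/p$. Fix a semistable model of $X_{\C_p}$. For a vertex $x$ of its dual graph let $C_x$ be the normalization of the corresponding component, $g_x$ its genus and $\val(x)$ the number of oriented edges starting at $x$. A point of $X(\C_p)$ \emph{lies over} $x$ if it reduces to a smooth point of the special fibre on this component.

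The component defines a Gauss norm $|u|_x$ on rational functions. For a rational differential $\eta$ we put $|\eta|_x=|\eta/\eta_0|_x$, where $\eta_0$ generates the relative dualizing sheaf at the generic point of the component. The model is smooth at that point, so
\begin{equation}\label{eq:du}
  |du|_x\leq|u|_x.
\end{equation}

The points which reduce to a given smooth point form an open disc $|s|<1$. Those which reduce to the node of an oriented edge $\eps$, from $x$ to $y$, form an annulus $1<|s|<\rho_\eps$, where the end $|s|=1$ belongs to $x$. For $u=\sum u_is^i\neq0$ without poles on this annulus put
\begin{equation*}
  |u|_r=|u\,ds/s|_r=\max_i|u_i|r^i .
\end{equation*}
For rational functions and differentials these norms tend to $|\cdot|_x$ and $|\cdot|_y$ at the two ends. The same holds at the boundary of a residue disc. The function $\log|u|_r$ of $\log r$ is convex and piecewise linear with integral slopes, and it is linear if $u$ has no zeros on the annulus. We denote its slope at the end $x$ by $\sigma_\eps(u)$, and we define $\sigma_\eps(\eta)$ in the same way. If $\bar\eps$ is the opposite edge then
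\begin{equation}\label{eq:convex}
  \sigma_\eps(u)+\sigma_{\bar\eps}(u)\leq0,
\end{equation}
with equality in the absence of zeros, and likewise for differentials.

After scaling to norm one, $u$ and $\eta$ reduce to a function and a differential on $C_x$. Their orders at the point given by $\eps$ are $-\sigma_\eps(u)$ and $-\sigma_\eps(\eta)-1$. At any other point the order is the number of zeros minus the number of poles in the residue disc. Taking degrees on $C_x$ gives
\begin{align}
  \sum_{\eps\text{ from }x}\sigma_\eps(u)&=\deg_x\dv u,\label{eq:degu}\\
  \sum_{\eps\text{ from }x}\sigma_\eps(\eta)&=\deg_x\dv\eta-\bigl(2g_x-2+\val(x)\bigr),\label{eq:degeta}
\end{align}
where $\deg_x$ is the degree of the part of a divisor which lies over $x$.

\smallskip

Now let $X$ be defined over a number field $K$ of degree $d$, with semistable reduction. The line $\det H^0(X,\Omega^1)$ has a norm $\|\cdot\|_v$ at every place. At a finite place it comes from the lattice of sections of the dualizing sheaf, which is the same for all semistable models. At an infinite place it comes from the product $\frac i2\int\eta\wedge\bar\eta'$. With $d_v$ the local degree, the stable Faltings height is
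\begin{equation}\label{eq:faltings}
  h(X)=-\sum_v\frac{d_v}{d}\log\|\xi\|_v,\qquad 0\neq\xi\in\det H^0(X,\Omega^1).
\end{equation}
Let $\mathbb F_v$ be the residue field at a finite place $v$, and let $\delta_v$ be the number of nodes in the geometric fibre of the minimal regular model at $v$. Noether's formula (\cite[Th.\ 6]{faltings}, \cite{MB}) reads
\begin{equation*}
  12\,d\,h(X)=\omega_{\rm Ar}^2+\sum_v\delta_v\log\#\mathbb F_v+\sum_{K\hookrightarrow\C}\bigl(\delta_{\rm Fal}-4g\log2\pi\bigr).
\end{equation*}
Here $\omega_{\rm Ar}^2\geq0$ by \cite[Th.\ 5]{faltings} (it vanishes for $g=1$), and $\delta_{\rm Fal}>-2g\log(2\pi^4)$ by \cite[Cor.\ 1.2]{wilms}. Therefore
\begin{equation}\label{eq:noether}
  \frac1d\sum_v\delta_v\log\#\mathbb F_v\leq12\,h(X)+18g.
\end{equation}

Lastly, we use the following weak form of the explicit torsion bound of Gaudron and R\'emond \cite{GR}. There is a $\kappa_0=\kappa_0(g)$ such that every abelian variety $J$ of dimension $g$ over a number field $K$ of degree $d$ satisfies
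\begin{equation}\label{eq:GR}
  \#J(K)_{\rm tors}\leq c(g)\bigl(d\max(1,h(J))\bigr)^{\kappa_0},
\end{equation}
where $h(J)$ is the stable Faltings height. For the Jacobian of $X$ one has $h(J)=h(X)$.

\section{Local description of the differential $d\phi/\phi$}\label{sec:local}

Let $\phi$ be a Belyi function on $X$ and fix an embedding $\Qb\subset\C_p$. Consider the stable model of $X$ together with its marked points, and let $\Gamma$ be its dual graph. Stability means that for every vertex $x$
\begin{equation}\label{eq:stable}
  2g_x-2+\val(x)+\#\{\text{marked points over }x\}>0.
\end{equation}
These numbers add up to $\chi+\#Z$, so $\Gamma$ has at most $2\chi$ vertices. Neither $\phi$ nor $\omega$ has a zero or a pole on the annuli of this model.

By the \emph{slopes} of $\phi$ we mean the integers $\sigma_\eps(\phi)$, for the oriented edges $\eps$ of $\Gamma$, together with the integers $n_j$. Put
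\begin{equation*}
  L=\max\{-\log|a|_p\ :\ a\text{ is a non-zero slope of }\phi\},\qquad A=(2\chi)^{2\chi}.
\end{equation*}

\begin{prop}\label{prop:local}
For every vertex $x$ of $\Gamma$ we have $0\leq-\log|\omega|_x\leq AL$.
\end{prop}

\begin{proof}
Put $\lambda(x)=-\log|\omega|_x$. It is non-negative by \eqref{eq:du}. We will show that for every vertex $x_0$ with $\lambda(x_0)>L$ there is a vertex $y$ such that
\begin{equation}\label{eq:descent}
  \lambda(y)<\lambda(x_0)\leq2\chi\,\lambda(y).
\end{equation}
Applying this fewer than $2\chi$ times we reach a vertex with $\lambda\leq L$, and the proposition follows.

Consider the subgraph induced on the vertices with $\lambda\geq\lambda(x_0)$, and let $V$ be the vertex set of its connected component through $x_0$. Let $\partial V$ be the set of oriented edges leaving $V$. Each of them ends at a vertex with $\lambda<\lambda(x_0)$. Let $Z_V$ be the set of points of $Z$ which lie over $V$.

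\smallskip
\textsc{Step I:} No $P_j$ lies over $V$, and $\sigma_\eps(\phi)=0$ for every edge $\eps$ starting in $V$.

Let $\eps$ start at $x\in V$ and put $a=\sigma_\eps(\phi)$. On the annulus we have $\phi=\gamma s^a(1+\psi)$, with $\gamma$ constant and $|\psi|<1$. Since $\log(1+\psi)$ is analytic there, the coefficient of $ds/s$ in $\omega$ is $a$. Hence $|a|_p\leq|\omega|_x<\exp(-L)$, which forces $a=0$. If $P_j$ were over $x$, the expansion of $\omega$ in its residue disc would give $|n_j|_p\leq|\omega|_x$ in the same way, contrary to the definition of $L$.

\smallskip
\textsc{Step II:} We count the zeros of $\omega$. For an edge $\eps$ from $x$ to $y$ we have
\begin{equation}\label{eq:linear}
  \lambda(x)-\lambda(y)=\sigma_\eps(\omega)\log\rho_\eps,
\end{equation}
so that $\sigma_\eps(\omega)\geq1$ for $\eps\in\partial V$. Add the equations \eqref{eq:degeta} for $x\in V$. The edges inside $V$ cancel. By Step I the marked points over $V$ are those of $Z_V$, and $\omega$ has order $e_z-1$ at $z$. Hence \eqref{eq:stable} and \eqref{eq:count} give
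\begin{equation}\label{eq:omega}
  0\leq\sum_{\eps\in\partial V}\sigma_\eps(\omega)<\sum_{z\in Z_V}e_z\leq2\chi.
\end{equation}
In particular $Z_V$ contains a point $z$. The function $\phi$ is invertible on the residue disc of $z$ and $\phi(z)=1$, so $|\phi|_x=1$ at the vertex below $z$. By Step I it follows that $|\phi|_x=1$ for all $x\in V$ and for all end points $x$ of edges in $\partial V$.

\smallskip
\textsc{Step III:} We count the zeros of $u=\phi-1$. This function has no poles over $V$ or on the annuli, and it vanishes to order $e_z$ at every $z\in Z_V$. Adding the equations \eqref{eq:degu} and using \eqref{eq:convex} for the edges inside $V$, we get
\begin{equation*}
  \sum_{\eps\in\partial V}\sigma_\eps(u)\geq\sum_{z\in Z_V}e_z.
\end{equation*}
Comparison with \eqref{eq:omega} yields an edge $\eps\in\partial V$, from $x$ to $y$ say, such that $\sigma_\eps(u)\geq\sigma+1$, where $\sigma=\sigma_\eps(\omega)<2\chi$. By Step II we have $|u|_y\leq1$ and $|du|_x=|\omega|_x$. Convexity and \eqref{eq:du} now give
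\begin{equation*}
  1\geq|u|_y\geq|u|_x\,\rho_\eps^{\sigma+1}\geq|\omega|_x\,\rho_\eps^{\sigma+1}=|\omega|_y\,\rho_\eps .
\end{equation*}
Thus $\log\rho_\eps\leq\lambda(y)$. By \eqref{eq:linear} we obtain $\lambda(x_0)\leq\lambda(x)\leq(1+\sigma)\lambda(y)$, which proves \eqref{eq:descent}.
\end{proof}

The next lemma restricts the slopes in terms of the reduction of the unmarked curve.

\begin{lem}\label{lem:slopes}
Let $X$, $\phi$ and all marked points be defined over a number field $K$ over which $X$ has semistable reduction, and let $v$ be a finite place of $K$. There is an integer $\tau$ with $1\leq\tau\leq\max(1,\delta_v)^g$ such that every slope $a$ of $\phi$ at $v$ satisfies
\begin{equation}\label{eq:slopes}
  -N\leq a\leq N,\qquad \tau a=\sum_{j=1}^{n-1}\gamma_jn_j\quad\text{with }\gamma_j\in\Z\cap[-\tau,\tau].
\end{equation}
\end{lem}

\begin{proof}
We work over the completed maximal unramified extension of $K_v$, with uniformizer $\varpi$. The marked points reduce to smooth points of the fibre of the minimal regular model. Blowing up smooth points of the fibre repeatedly, we obtain a regular semistable model on which their reductions are distinct. Its dual graph $G$ arises by attaching trees to a graph with $\delta_v$ edges and first Betti number at most $g$. A spanning tree is determined by the edges which it omits, so the number $\tau$ of spanning trees of $G$ is at most $\max(1,\delta_v)^g$.

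Let $m_x$ be the order of $\phi$ along the component $x$. All annuli of the regular model have $\rho_\eps=|\varpi|^{-1}$, so $\sigma_\eps(\phi)=m_x-m_y$ on an edge from $x$ to $y$. By \eqref{eq:degu} these numbers form the electrical current in $G$, with unit resistances, when a current $n_j$ enters at the vertex below $P_j$ for each $j$.

By Kirchhoff's theorem \cite[Ch.\ II.1]{bollobas} the unit current between two vertices takes its values in $\tau^{-1}\Z\cap[-1,1]$. Our current is a sum of $N$ unit currents. It is also equal to $\sum_{j<n}n_jI_j$, where $I_j$ is the unit current from the vertex of $P_j$ to that of $P_n$. So its values satisfy \eqref{eq:slopes}.

The stable marked model is a contraction of the regular one. Each edge of $\Gamma$ is a chain of edges of $G$ along which the slope of $\phi$ is constant. This proves \eqref{eq:slopes} for the edges of $\Gamma$. For $a=n_j$ it is clear, because $\sum_jn_j=0$.
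\end{proof}

\section{The height of a Belyi curve}\label{sec:height}

We can now bound the height. The second inequality below is the one used in the rest of the paper.

\begin{thm}\label{thm:height}
Let $\phi$ be a Belyi function of degree $N$, with $n$ distinct zeros and poles, on a curve $X$ of genus $g\geq1$. If $X$ and $\phi$ are defined over a number field $K$ of degree $d$, then
\begin{equation}\label{eq:h1}
  h(X)\leq c(g,n)\,d^{gn}(\log N)^{gn+1}.
\end{equation}
If moreover $\dv\phi=qD$, with $q\geq1$ an integer and $D$ a divisor of size $b$, then
\begin{equation}\label{eq:h2}
  h(X)\leq c(g,n)\,b\,(d\log N)^g.
\end{equation}
\end{thm}

Fix $z\in Z$ and put $e=e_z$. After an extension of $K$ whose degree is bounded in terms of $g$ and $n$, we may assume that the marked points are rational, that there is a formal parameter $t$ at $z$, defined over $K$, with
\begin{equation*}
  t^e=\phi-1,
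\end{equation*}
and that $X$ has semistable reduction. For the second condition one adjoins an $e$-th root of the leading coefficient of $\phi-1$, and for the third the $15$-torsion of the Jacobian. For a finite place $v$ let $L_v$ be the number $L$ of Section \ref{sec:local}. By Lemma \ref{lem:slopes} we have $0\leq L_v\leq\log N$, and $L_v=0$ for almost all $v$. The theorem rests on the following estimate.

\begin{prop}\label{prop:wronski}
With $B=g^2A$ we have
\begin{equation*}
  h(X)\leq\frac g2\log g+B\sum_{v\text{ finite}}\frac{d_v}{d}L_v .
\end{equation*}
\end{prop}

\begin{proof}\
\par
\textsc{Step I:} Let $\ell_1<\cdots<\ell_g\leq2g-1$ be the gap sequence of $z$, so that the orders at $z$ of the holomorphic differentials are the numbers $\ell_i-1$. Put $\ell=\sum\ell_i\leq2g^2$. Given a local parameter $s$ at $z$, expand $\eta=\sum_{i\geq1}a_i(\eta)s^{i-1}ds$, and define a linear form on $\det H^0(X,\Omega^1)$ by
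\begin{equation*}
  W_s(\eta_1\wedge\cdots\wedge\eta_g)=\det\bigl(a_{\ell_i}(\eta_j)\bigr).
\end{equation*}
Up to a numerical factor this is the leading coefficient of the Wronskian at $z$. On a basis with $\ord_z\eta_i=\ell_i-1$ its value is the product of the leading coefficients of the $\eta_i$. Hence $W_s\neq0$ and
\begin{equation}\label{eq:change}
  W_t=\Bigl(\frac{ds}{dt}(z)\Bigr)^{\ell}\,W_s .
\end{equation}
As $W_t$ is defined over $K$, the product formula and \eqref{eq:faltings} give
\begin{equation*}
  h(X)=\sum_v\frac{d_v}{d}\log\|W_t\|_v ,
\end{equation*}
where $\|W_t\|_v$ is the operator norm.

\smallskip
\textsc{Step II:} Let $v$ be infinite, and let $U$ be the connected component of $\{|\phi-1|<1\}$ which contains $z$. Through $\phi-1$ it is a finite connected cover of the unit disc, branched only over $0$. So $t$ extends to an isomorphism of $U$ onto the unit disc, and in this parameter
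\begin{equation*}
  \|\eta\|^2\geq\frac i2\int_U\eta\wedge\bar\eta=\pi\sum_{j\geq1}\frac{|a_j(\eta)|^2}{j}.
\end{equation*}
The form $a_{\ell_i}$ therefore has norm at most $\sqrt{\ell_i/\pi}\leq\sqrt g$. Hadamard's inequality gives $\|W_t\|_v\leq g^{g/2}$.

\smallskip
\textsc{Step III:} Let $v$ be finite. Let $z$ lie over the vertex $x$ of $\Gamma$, and let $s$ be a coordinate on its residue disc with $s(z)=0$. Sections of the dualizing sheaf have integral expansions in $s$, so $\|W_s\|_v\leq1$. Write $\phi-1=u_es^e+\cdots$, so that $\omega=(eu_es^{e-1}+\cdots)ds$. Since $\omega$ has no pole and no other zero in the disc, we have $|eu_e|=|\omega|_x$. Proposition \ref{prop:local} gives $-\log|u_e|\leq AL_v$. Finally $(dt/ds)(z)^e=u_e$ and $e\geq2$, so by \eqref{eq:change}
\begin{equation*}
  \log\|W_t\|_v\leq\frac\ell e\,AL_v\leq BL_v .\qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:height}]
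Put $M=48Bd\log N$. If $\delta_v\geq M$ then, as $\log\#\mathbb F_v>1/2$,
\begin{equation*}
  B\,\frac{d_v}{d}L_v\leq B\log N\leq\frac{1}{24d}\,\delta_v\log\#\mathbb F_v .
\end{equation*}
By \eqref{eq:noether} these places contribute at most $\frac12h(X)+g$ to the bound of Proposition \ref{prop:wronski}.

Let $\Lambda$ be the least common multiple of all non-zero integers $a$ which satisfy \eqref{eq:slopes} for some positive integer $\tau\leq M^g$. If $\delta_v<M$ and $v$ lies above $p$, then $L_v\leq-\log|\Lambda|_p$ by Lemma \ref{lem:slopes}. Since $\sum_{v|p}d_v=d$, these places contribute at most $B\log\Lambda$. We conclude that
\begin{equation}\label{eq:lcm}
  h(X)\leq2B\log\Lambda+g\log g+2g.
\end{equation}

At most $M^g(2M^g+1)^{n-1}$ integers $a$ occur in the definition of $\Lambda$, each of absolute value at most $N$. This gives \eqref{eq:h1}. If $\dv\phi=qD$ then $N=qb$, and \eqref{eq:slopes} shows that $\tau a$ is $q$ times a non-zero integer of absolute value at most $bM^g$. So $\Lambda$ divides $q\cdot\lcm(1,2,\dots,\lfloor bM^g\rfloor)$. Chebyshev's estimate gives $\log\Lambda\leq\log N+2bM^g$, and \eqref{eq:h2} follows from \eqref{eq:lcm}.
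\end{proof}

\section{The order of a Belyi divisor}\label{sec:torsion}

Here is the precise form of \eqref{intro:torsion}.

\begin{thm}\label{thm:torsion}
Let $D$ be a Belyi divisor of size $b$ on a curve $X$ of genus $g\geq1$, and let $X$ and $D$ be defined over a number field $K$ of degree $d$. The Belyi functions whose divisor is a positive multiple of $D$ are the positive powers of one of them. If $qD$ is the divisor of the latter, then
\begin{equation*}
  \ord(D)\leq q\leq c(g,b)\,d^{\kappa},
\end{equation*}
where $\kappa=\kappa(g)$ depends only on $g$. In particular, for given $g$, $b$ and $d$ there are only finitely many such pairs $(X,D)$ up to isomorphism over $\Qb$.
\end{thm}

\begin{proof}
In this proof the constants depend on $g$ and $b$; note that $n\leq2b$. Let $m=\ord(D)$ and choose $\phi_0\in K(X)$ with divisor $mD$. The set $Z$ of zeros of $d\phi_0/\phi_0$ is non-empty and has at most $\chi$ elements. They become rational over an extension $K'$ of $K$ of degree at most $\chi!$. Scale $\phi_0$ so that it takes the value $1$ at one of them.

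A function whose divisor is a positive multiple of $D$ has the form $\gamma\phi_0^i$ with $i\geq1$. It is a Belyi function if and only if it equals $1$ on $Z$, that is, if and only if $\gamma=1$ and $\phi_0(z)^i=1$ for all $z\in Z$. By hypothesis this happens for some $i$. So the values $\phi_0(z)$ generate a finite subgroup of $K'^*$. Its order $j$ satisfies $j\leq2[K':\Q]^2\leq cd^2$. The Belyi functions in question are the powers of $\phi=\phi_0^j$, and $q=jm$.

The function $\phi$ is defined over $K'$ and has degree $bjm\leq cd^2m$. From \eqref{eq:h2} we get $h(X)\leq c\,(d\log(2dm))^g$. The class of $D$ is a $K$-rational point of order $m$ on the Jacobian, so \eqref{eq:GR} gives
\begin{equation*}
  m\leq c\,d^{(g+1)\kappa_0}\bigl(\log(2dm)\bigr)^{g\kappa_0}\leq c\,d^{(g+1)\kappa_0}(dm)^{1/2}.
\end{equation*}
Hence $q=jm\leq cd^\kappa$ with $\kappa=2(g+1)\kappa_0+3$. The last assertion holds because there are only finitely many Belyi covers of each degree.
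\end{proof}

\section{Plane trees and periodic square roots}\label{sec:cf}

A continued fraction over $K$, with complete quotients $\alpha_0,\alpha_1,\dots$, is \emph{quasi-periodic} if $\alpha_{i+r}\in K^*\alpha_i$ for some $i,r\geq1$. Periodic continued fractions are quasi-periodic. We call two polynomials $f_1,f_2$ \emph{equivalent} if $f_2(x)=af_1(bx)$ with $a,b\in\Qb^*$. Our goal is the finiteness theorem announced in the introduction.

\begin{thm}\label{thm:cf}
Let $k\geq3$, $d\geq1$ and $g=\lfloor(k-1)/2\rfloor$. Consider all squarefree polynomials $f\in K[x]$ of degree $k$, over all number fields $K$ of degree at most $d$, such that $f(0)$ is a non-zero square and the continued fraction of $\sqrt f\in K((x))$ is quasi-periodic. They fall into at most $c(k)\,d^{k\kappa(g)}$ equivalence classes.
\end{thm}

We deduce it from a statement about trees. A \emph{Shabat polynomial} is a non-constant $T\in\Qb[x]$ whose finite critical values lie in $\{\pm1\}$. The set $T^{-1}([-1,1])$ is a plane tree with $\deg T$ edges. Its vertices are the roots of $T^2-1$, and their valences are the multiplicities. In this way plane trees correspond bijectively to Shabat polynomials up to $T\mapsto\pm T(\alpha x+\beta)$, and $\mathrm{Gal}(\Qb/\Q)$ acts on them \cite[Ch.\ 2]{LZ}.

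If $C_r$ is the Chebyshev polynomial of degree $r$, then the tree of $C_r\circ T$ is obtained by cutting each edge of the tree of $T$ into $r$ edges. A tree is \emph{primitive} if it does not arise in this way with $r\geq2$. Subdivision commutes with the Galois action and does not change the size of an orbit.

\begin{prop}\label{prop:trees}
A primitive plane tree with $E$ edges and $2g+2\geq4$ vertices of odd valence has at least $c(g)\,E^{1/\kappa(g)}$ Galois conjugates.
\end{prop}

\begin{proof}
Let $\nu$ be the number of conjugates. Choose the Shabat polynomial $T$ so that $0$ and $1$ are vertices of odd valence. Each tree has at most $2(2g+2)^2$ such polynomials. So the coefficients of $T$ generate a field $K$ of degree at most $2(2g+2)^2\nu$.

As in \cite{pakovich}, write $T^2-1=RQ^2$ with $R,Q\in K[x]$ and $R$ squarefree of degree $2g+2$. Let $X$ be the curve $y^2=R(x)$, with hyperelliptic involution $\iota$, and put $\beta=T+Qy$. Then $\beta\cdot\iota^*\beta=1$ and $\dv\beta=ED$, where $D$ is the difference of the two points at infinity, in a suitable order. With $J(w)=\frac12(w+w^{-1})$ we have
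\begin{equation*}
  J\circ\beta=T\circ x .
\end{equation*}
The right hand side is branched only over $\pm1$ and $\infty$. So $\beta$ is branched only over $0,\pm1,\infty$, and $\beta^2$ is a Belyi function. Thus $D$ is a Belyi divisor of size one, defined over $K$. By Theorem \ref{thm:torsion} we have $\beta^2=\phi^i$, where $\phi$ is a Belyi function of degree $q\leq c(g)\nu^\kappa$. As $2E=iq$, it remains to show that $i\leq2$.

The function $\phi\cdot\iota^*\phi$ is constant. Hence the set $Z$ of zeros of $d\phi/\phi$ is stable under $\iota$, and evaluation on $Z$ shows that the constant is $1$. If $i$ is even put $\psi=\phi$ and $r=i/2$. If $i$ is odd put $\psi=\beta\phi^{(1-i)/2}$, so that $\psi^2=\phi$, and put $r=i$. In both cases $\beta=\pm\psi^r$, we have $\psi\cdot\iota^*\psi=1$, and $\psi$ is branched only over $0,\pm1,\infty$. It follows that $J\circ\psi=T_1\circ x$ for a Shabat polynomial $T_1$, and that $T=\pm C_r\circ T_1$. The tree is primitive, so $r=1$.
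\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cf}]
Put $\xi=1/x$ and $F(\xi)=\xi^kf(1/\xi)$. This is a squarefree polynomial of degree $k$ with $F(0)\neq0$. Quasi-periodicity means that some complete quotient is fixed by a matrix
\begin{equation*}
  \begin{pmatrix}a_i&1\\1&0\end{pmatrix}\cdots
  \begin{pmatrix}a_{i+r-1}&1\\1&0\end{pmatrix}
  \begin{pmatrix}\gamma&0\\0&1\end{pmatrix},
\end{equation*}
where $\gamma\in K^*$ and the partial quotients $a_j\in K[\xi]$ are non-constant. This matrix is not scalar. After conjugation we find that $\sqrt f$ is fixed by a non-scalar matrix
$\left(\begin{smallmatrix}P&P_1\\U&U_1\end{smallmatrix}\right)\in GL_2(K[\xi])$.
Since $\sqrt f$ is irrational, this gives $U_1=P$ and $P_1=Uf=U\xi^{-k}F$. Hence $U=\xi^kS$ with $0\neq S\in K[\xi]$. The determinant $P^2-\xi^kFS^2$ is a non-zero constant, necessarily $P(0)^2$. So $T=P/P(0)\in K[\xi]$ satisfies
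\begin{equation}\label{eq:pell}
  T^2-1=P(0)^{-2}\,\xi^kFS^2,\qquad \deg T=k+\deg S .
\end{equation}

By \eqref{eq:pell} the polynomial $T^2-1$ has at most $1+k+\deg S=1+\deg T$ distinct roots. Counting the roots of $T'$ shows that it always has at least $1+\deg T$, with equality only if all finite critical values of $T$ are $\pm1$. Therefore $T$ is a Shabat polynomial and $\xi FS$ is squarefree. Its tree is a \emph{spider}: it consists of $k$ paths, the legs, which start at $0$ and end at the roots of $F$.

Dividing the lengths of the legs by their greatest common divisor gives a primitive spider, which has a Shabat polynomial with the same centre and the same end points. It has $2g+2$ vertices of odd valence and at most $d$ conjugates. By Proposition \ref{prop:trees} it has at most $c(k)d^\kappa$ edges, so there are at most $(c(k)d^\kappa)^k$ possibilities for it. A spider with centre $0$ determines the set of its end points up to a homothety, and hence it determines $f$ up to equivalence.
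\end{proof}

\begin{rem}
Let $f_1,f_2\in K[x]$ be as in the theorem, with $f_2(x)=af_1(bx)$. Then $a$ is a square in $K$ and $b^r\in K$, where $r$ is the greatest common divisor of the exponents occurring in $f_1$. So over a fixed field $K$ the number of classes remains finite when $a,b$ are restricted to $K^*$, except that polynomials in $x^r$ come in families $f_0(\gamma x^r)$, $\gamma\in K^*$, such as $1+\gamma x^3$.
\end{rem}

\begin{rem}
Conversely, every spider with $k$ legs gives a solution of \eqref{eq:pell}, and hence a quasi-periodic square root by Schmidt's criterion \cite{schmidt}. So the bound on $d$ cannot be dropped. For a primitive spider with $2g+1$ legs and $E$ edges the function $\beta$ has ramification index $2g+1$ above the centre, so $Z$ is a single point. Then $j=1$ in the proof of Theorem \ref{thm:torsion}, and $\ord(D)=q=E$. These are Belyi divisors of size one and of arbitrarily large order.
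\end{rem}

\section{Fuchsian equations with finite monodromy}\label{sec:ode}

Already for Lam\'e equations the order of a finite monodromy group is not bounded in terms of the local exponents \cite{BW,litcanu}. Our last result shows that it becomes bounded when the degree of the field of coefficients is fixed.

\begin{thm}\label{thm:ode}
Let $\theta=(\theta_1,\dots,\theta_k)$ be positive rational numbers, none of them an integer, and let $K\subset\C$ be a number field of degree $d$. Consider a Fuchsian equation
\begin{equation*}
  y''+a_1y'+a_2y=0,\qquad a_1,a_2\in K(x),
\end{equation*}
with exactly $k$ singular points on $\mathbb P^1$, at which the exponent differences are $\theta_1,\dots,\theta_k$. If its projective monodromy group $G$ is finite, then $\#G\leq c(\theta)\,d^{\kappa'}$, where $\kappa'$ depends only on $k$.
\end{thm}

\begin{proof}
Let $Q$ be the common denominator of the $\theta_i$, and let $w$ be a ratio of two independent solutions. It is an algebraic function with Galois group $G$. It is locally injective at the ordinary points, and at the $i$-th singular point a M\"obius transform of it equals $s^{\theta_i}$ for a local coordinate $s$. So the local monodromy there is non-trivial, has order dividing $Q$, and fixes the value of $w$.

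The local monodromies generate $G$, so $\#G\leq Q$ if $G$ is cyclic. By the classification of the finite subgroups of $PGL_2(\C)$ we may therefore assume that $G$ is dihedral of order $2r\geq6$. Choose $w$ so that $G$ consists of the maps $w\mapsto\zeta w^{\pm1}$ with $\zeta^r=1$. Let $X$ be the double cover of $\mathbb P^1$ with function field $\C(x,w^r)$. It is branched only at singular points, so its genus $g$ is less than $k/2$. The differential $\eta=dw/w$ lives on $X$ and is odd under the involution.

The rotations form the only cyclic subgroup of order $r$ in $G$. So the chosen $w$ is unique up to $w\mapsto\gamma w^{\pm1}$, and $\eta^2\in\C(x)\,dx^2$ is determined by the equation. The ratios of solutions are the solutions of a Schwarzian equation with coefficients in $K(x)$. Hence $\eta^2$ is invariant under $\mathrm{Aut}(\C/K)$, and $X$ and $\eta$ are defined over $K$.

The poles of $\eta$ are the points where $w\in\{0,\infty\}$. There the local monodromy is a rotation, so the double cover is unramified and the residue is $\pm1$ or $\pm\theta_i$. Thus
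\begin{equation*}
  D=Q\sum_{P\in X}\res_P(\eta)\,P
\end{equation*}
is an integral divisor, defined over $K$, and $\phi=w^{2rQ}$ has divisor $2rD$. A zero of $\eta$ lies over a singular point with $w\neq0,\infty$. The local monodromy there is a map $w\mapsto\zeta/w$, so $w^{2r}=1$ at this point, and the zero has order $2\theta_i-1$. It follows that $\phi$ is branched only over $0,1,\infty$. It also follows that $\eta$ has at most $2+2\sum\theta_i$ poles, so the size of $D$ is bounded in terms of $\theta$.

Let $m=\ord(D)$. If $g=0$ then $m=1$. If $g\geq1$ then $\phi$ is defined over $\Qb$, because its divisor is and because it equals $1$ at a zero of $\eta$. In that case Theorem \ref{thm:torsion} gives $m\leq c(\theta)d^{\kappa(g)}$. Now choose $\psi\in\C(X)$ with divisor $mD$. Then $(w^{Qm}/\psi)^{2r}$ is constant, so $w^{Qm}\in\C(X)$ is invariant under the rotations. Hence $r$ divides $Qm$, and $\#G\leq2Qm$.
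\end{proof}

\end{document}
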